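\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\ep}{\epsilon}
\newcommand{\p}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Isometries of instanton moduli spaces]{Isometries of instanton moduli spaces via the universal connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Instantons, $L^2$ metric, isometries, Uhlenbeck compactification}
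\subjclass[2020]{Primary: 58D27; Secondary: 53C07, 53C24}

\begin{abstract}
We prove an analogue for Yang--Mills instantons of the theorems of Royden and Masur--Wolf. Over a simply connected four-manifold whose instantons are unobstructed, every $L^2$ isometry of a component of the moduli space in which two bubbles can form on an irreducible background is induced by an isometry of the four-manifold. Consequently, a moduli space of large charge determines the Riemannian four-manifold. For the round four-sphere, the isometry group is $\SO(5)$ in every charge $k\ge 2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the isometries of moduli spaces of Yang--Mills instantons. Throughout, $X$ is a closed, simply connected, oriented Riemannian four-manifold, and $V$ is an $\SO(3)$ vector bundle over $X$ with \emph{charge}
\[ k=-p_1(V)/4. \]
The case $w_2(V)=0$ is that of the structure group $\SU(2)$. Let $M(V)$ be the moduli space of irreducible instantons (anti-self-dual connections) on $V$, with its $L^2$ metric. An orientation-preserving isometry $f\colon X\to X'$ with $f^*V'\cong V$ induces an isometry $f_*\colon M(V)\to M(V')$. The problem is whether there are any others.

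For Teichm\"uller space the corresponding problem was solved by Royden in the Teichm\"uller metric \cite{ro}, and by Masur--Wolf and Brock--Margalit in the Weil--Petersson metric \cite{mw} \cite{bm}. Kouvidakis and Pantev solved a holomorphic version for bundles over a curve \cite{kp}. For instantons, the results that we know of are confined to charge one. Groisser and Parker computed the metric for $X=S^4$ and $k=1$ \cite{gp1}. For $\SU(2)$, $k=1$ and $b^+(X)=0$, they showed that the boundary of the completion is a rescaled copy of $X$ \cite{gp2}, and Groisser showed that it is totally geodesic \cite{gr}. In higher charge, Feehan gave upper bounds for the metric and deduced that the volume and diameter are finite \cite{fe1}.

We treat higher charge in a setting that contains Feehan's. Following \cite{fe2}, call $(X,V)$ \emph{good} if $d_A^+$ is surjective for every instanton $A$, reducible or not, on every bundle with the same $w_2$ as $V$. The round $S^4$ is good \cite{ahs}. So is a generic metric whenever $w_2(V)\ne0$ or $b^+(X)=0$ \cite{fu} \cite[\S4.3]{dk}, and every $X$ has bundles of one of these two kinds. Call a component of $M(V)$ \emph{deep} if its closure in the Uhlenbeck compactification contains an irreducible instanton with two bubbles. Definitions are recalled in Section~\ref{prelim}.

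\begin{mthm}
Let $(X,V)$ and $(X',V')$ be good. Every isometry from a deep component of $M(V)$ onto a component of $M(V')$ is the restriction of $f_*$ for a unique orientation-preserving isometry $f\colon X\to X'$ with $f^*V'\cong V$.
\end{mthm}

Deep components exist once the charge is large, and so we obtain a Torelli theorem.

\begin{cor}\label{torelli}
Let $(X,V)$ and $(X',V')$ be good, with $k$ sufficiently large in terms of $X$ and $w_2(V)$; if $w_2(V)=0$, then $k\ge3$ suffices. Then $M(V)$ and $M(V')$ are isometric if and only if there is an orientation-preserving isometry $f\colon X\to X'$ with $f^*V'\cong V$.
\end{cor}

\begin{cor}\label{sphere}
For every $k\ge2$, the isometry group of the moduli space of $\SU(2)$ instantons of charge $k$ on the round $S^4$ is $\SO(5)$.
\end{cor}

Some hypotheses are needed. For $k=1$ on $S^4$ the metric is rotationally symmetric \cite{gp1}, so all of $\mathrm{O}(5)$ acts. Without simple connectivity, the Nahm transform gives isometries between moduli spaces of unitary instantons over dual tori \cite{bvb}. We do not treat $\SU(2)$ with $b^+(X)>0$, where the trivial connection is obstructed.

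The proof takes place in the metric completion of $M(V)$. Its principal boundary stratum consists of pairs $([A],x)$, where $A$ has charge $k-1$ and $x\in X$. We compute the metric near this stratum accurately enough to see the connection on its normal bundle, and find that this connection contains the instanton $A$ itself. An isometry must preserve the normal connection, and so it agrees with some $f_*$ on the stratum. Finally, the stratum crosses itself where there are two bubbles, and this forces agreement everywhere.

The technique of extending an isometry to the completion and identifying it on the strata is due to Masur and Wolf \cite{mw}. We distinguish the strata by their local topology, as Brock and Margalit do in an argument that they attribute to Bestvina \cite{bm}. Approximating tangent vectors by contractions of the curvature goes back to Groisser and Parker \cite{gp2}, and was used with a nontrivial background by Groisser and Sadun \cite{gs}.

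\section{Preliminaries}\label{prelim}

Our general reference is \cite{dk}. From now on every pair $(X,V)$ is good. The letter $C$ denotes constants that are independent of the connections and small parameters under discussion.

\p{Moduli space.} We identify $V$ with its adjoint bundle, normed so that an instanton has $\int|F_A|^2=8\pi^2k$. A connection is \emph{reducible} if $V$ has a nonzero parallel section. Bundles are classified by $w_2$ and the charge, and $V_\ell$ denotes the bundle with the same $w_2$ as $V$ and charge $k-\ell$.

The space $M=M(V)$ is a manifold of dimension $d=8k-3(1+b^+(X))$. Its tangent space at $[A]$ is the kernel $H_A$ of $D_A=(d_A^*,d_A^+)$. If $\Pi_A$ is the $L^2$ projection to $H_A$, then a path of instantons has speed $\|\Pi_A\dot A\|_2$ in the $L^2$ metric $g_M$. Distinct components are at infinite distance. Each bundle has finitely many reducible instantons. If $d\ge0$, a smooth slice identifies a neighborhood of any one of them with a neighborhood of the vertex in $\C^n/S^1$, where $2n-1=d$. The moduli spaces over $S^4$ are connected \cite{ta1}.

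\p{Ideal instantons.} An \emph{ideal instanton} is a pair $([A],x_1+\dots+x_\ell)$, where $A$ is an instanton on $V_\ell$ and the \emph{bubbles} $x_j$ are points of $X$. Its \emph{energy measure} is $|F_A|^2+8\pi^2\sum\delta_{x_j}$. A sequence converges if the energy measures converge weakly and, up to gauge, the connections converge smoothly on compact sets away from the limiting bubbles. The space $\Mb=\Mb(V)$ of ideal instantons is compact and metrizable \cite[\S4.4]{dk}. We write $\partial M=\Mb-M$.

Smooth convergence may be replaced by $L^2$ convergence in this definition. Indeed, by compactness we may assume that there is also a limit in the smooth sense. The gauge transformations comparing the two modes of convergence are bounded in $W^{1,2}_{\mathrm{loc}}$ off a finite set, and a weak limit of them identifies the two limiting connections. The energy measures then show that the bubbles agree.

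We need the following part of the gluing theorem of Taubes and Donaldson \cite{ta2} \cite{do1} \cite[\S\S7.2, 7.3, 8.2]{dk}.

\begin{thm}\label{gluing}
Let $z=([A],x_1+\dots+x_\ell)$, with $A$ irreducible and the $x_j$ distinct. Every neighborhood of $z$ contains an open subset of $M$ that is homeomorphic to $\R^{d-3\ell}\times\SO(3)^\ell$ and contains all points of $M$ sufficiently close to $z$.
\end{thm}

\p{Taubes's norm.} Set
\[ \|\omega\|_\sharp=\|\omega\|_2+\sup_{x\in X}\int_X\frac{|\omega|}{\dist(x,\cdot)^2}. \]
On two-forms this norm is scale invariant. With $\|b\|_{1,2}=\|b\|_2+\|\nabla_Ab\|_2$, the Kato, Sobolev and Hardy inequalities give
\begin{equation}\label{hardy}
\bigl\|\,|b|\,|b'|\,\bigr\|_\sharp\le C\|b\|_{1,2}\|b'\|_{1,2}.
\end{equation}

\begin{lem}\label{sharp}
Every instanton $A$ on $V$ has $\|F_A\|_\sharp\le C$.
\end{lem}

\begin{proof}
Let $\phi=(1+|F_A|^2)^{1/2}$. The Weitzenb\"ock formula and the refined Kato inequality $|\nabla|F_A||^2\le\frac23|\nabla F_A|^2$ \cite{ra} give
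\[ -d^*d\phi\ge\frac{|d\phi|^2}{2\phi}-C\phi^2. \]
Integrating over $X$, we find that $\phi^{1/2}$ is bounded in $W^{1,2}$. Now apply \eqref{hardy}.
\end{proof}

\p{Taubes's projection.} The next construction is due to Taubes \cite[\S5]{ta3}; see also \cite{fl}. We include the proof because we need the derivative estimate.

\begin{thm}\label{proj}
Let $A$ be a connection on $V$ with $\delta=\|F_A^+\|_\sharp$ sufficiently small. There is a self-dual form $u$, depending smoothly and gauge equivariantly on $A$, such that $P(A)=A+d_A^*u$ is an instanton and
\[ \|u\|_\infty+\|\nabla_Au\|_{1,2}\le C\delta. \]
In particular $\|F_{P(A)}-F_A\|_2\le C\delta$. If a path through $A$ has velocity $\alpha$, then
\begin{equation}\label{dP}
\bigl\|\Pi_{P(A)}\bigl(dP(\alpha)-\alpha\bigr)\bigr\|_2\le C\delta\|\alpha\|_2 .
\end{equation}
\end{thm}

\begin{proof}
For a good pair, the least eigenvalue of $\Delta=d_A^+d_A^*$ on self-dual forms has a positive lower bound, uniformly over all $A$ with $\|F_A^+\|_2$ small. This is a consequence of Sedlacek's compactness theorem \cite{se}; see \cite[\S3]{fe2}. The Weitzenb\"ock formula for $\Delta$ involves only $F_A^+$ and the curvature of $X$, so
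\begin{equation}\label{coercive}
\|u\|_4+\|\nabla_Au\|_2\le C\|d_A^*u\|_2 .
\end{equation}
The same formula, Kato's inequality and the Green function of $d^*d+1$ give $\|u\|_\infty\le C(\|\Delta u\|_\sharp+\|u\|_4+\delta\|u\|_\infty)$. Hence $\|u\|_\infty$ and $\|\nabla_A^*\nabla_Au\|_2$ are at most $C\|\Delta u\|_\sharp$. Integration by parts gives $\|\nabla_Au\|_4^2\le C\|u\|_\infty\|\nabla_A^2u\|_2$ and
\[ \|\nabla_A^2u\|_2^2\le\|\nabla_A^*\nabla_Au\|_2^2+C\int(1+|F_A|)\bigl(|\nabla_Au|^2+|u||\nabla_A^2u|\bigr). \]
Since $\|F_A\|_2$ is bounded, $\|\nabla_Au\|_{1,2}\le C\|\Delta u\|_\sharp$. By \eqref{hardy}, the equation
\[ \Delta u=-F_A^+-(d_A^*u\wedge d_A^*u)^+ \]
can therefore be solved by contraction. Smoothness follows from elliptic regularity and the implicit function theorem.

Write $b=d_A^*u$, and let a dot between two tensors denote a universal bilinear operation. Then $dP(\alpha)=\alpha+\alpha\cdot u+d_A^*\dot u$. This form lies in the kernel of $d^+_{P(A)}$, so it is orthogonal to $d^*_{P(A)}\dot u=d_A^*\dot u+b\cdot\dot u$. By \eqref{coercive} we have $\|b\cdot\dot u\|_2\le C\delta\|d_A^*\dot u\|_2$, and it follows that $\|d_A^*\dot u\|_2\le C\|\alpha\|_2$. Finally, $\Pi_{P(A)}$ annihilates $d^*_{P(A)}\dot u$, so the left side of \eqref{dP} is at most $\|\alpha\cdot u-b\cdot\dot u\|_2\le C\delta\|\alpha\|_2$.
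\end{proof}

\p{Universal connection.} Over $M(V)\times X$ there is a universal $\SO(3)$ bundle $\VV$ with a natural connection \cite[\S5.2]{dk}. Its restriction to $\{[A]\}\times X$ is $A$, and its parallel transport along $M(V)$ is given by lifting paths so that $\dot A\in H_A$. For $h\in H_A$ and $v,w\in T_xX$, its curvature satisfies
\begin{equation}\label{univ}
F_\VV(v,w)=F_A(v,w),\qquad F_\VV(h,w)=h(w).
\end{equation}
We write $\Lambda^+$ for the bundle of self-dual forms on $X$ with its Levi-Civita connection, and also for its pullback to $M(V)\times X$.

\section{The completion}\label{compl}

Donaldson conjectured that $\Mb$ is the metric completion of $M$ \cite{do2}, and Feehan announced this for generic metrics with $w_2(V)\neq 0$ or $b^+(X)=0$ \cite[Thm.~1.2]{fe1}. In this section we give a proof for all good pairs.

\begin{thm}\label{completion}
Every ideal instanton with at least one bubble is a limit of points of $M$. If $d\ge0$, then the identity map of $M$ extends to a homeomorphism from its metric completion onto $\Mb$.
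\end{thm}

In particular, the closures of the components of $M$ are disjoint and open in $\Mb$.

\subsection{Grafting.} Fix $z=([A],\sum m_jx_j)$ with at least one bubble, where the $x_j$ are distinct. The following construction is made at all of the $x_j$ at once, and we drop the index.

Take normal coordinates $\xi$ at $x$, and write $A$ in radial gauge, so that $|A|\le C|\xi|$. Let $J$ be an instanton of charge $m$ on $S^4=\R^4\cup\{\infty\}$ with a frame at $\infty$. For small $R,\eta>0$, call $J$ \emph{concentrated} if
\[ |F_J|\le\eta R^2|\xi|^{-4}\quad\text{for }|\xi|\ge R. \]
In the radial gauge from $\infty$ we then have $|J|\le C\eta R^2|\xi|^{-3}$ for $|\xi|\ge R$. Let $\chi=\chi(|\xi|/R)$ be a cutoff equal to $1$ for $|\xi|\le R$ and to $0$ for $|\xi|\ge2R$. We call $G=\chi J+(1-\chi)A$ an \emph{$(R,\eta)$-graft}. It is a connection on a bundle isomorphic to $V$.

\begin{lem}\label{graft}
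Every $(R,\eta)$-graft $G$ has $\|F_G^+\|_\sharp\le C(\eta+R^2)$. Up to gauge, any two are joined by a path of $(R,\eta)$-grafts of $L^2$ length at most $CR$.
\end{lem}

\begin{proof}
We have
\[ F_G=\chi F_J+(1-\chi)F_A+d\chi\wedge(J-A)-\chi(1-\chi)(J-A)\wedge(J-A). \]
The metric is Euclidean up to $O(R^2)$, so the self-dual part of the first term is at most $CR^2\chi|F_J|$. Its norm is $O(R^2)$ by scale invariance and Lemma~\ref{sharp} for $S^4$. The last two terms are supported where $R\le|\xi|\le2R$, and are $O(1+\eta R^{-2})$. This gives the first statement.

Let $J_s$ be obtained by shrinking $J$ by the factor $s\in(0,1]$. It remains concentrated. The velocity of the corresponding path of grafts is $-s^{-1}\chi\,\iota_\xi F_{J_s}$, whose $L^2$ norm is at most $C\|\,|\xi|F_J\|_2\le CR$.

Any two framed instantons of charge $m$ are joined by a smooth path, since the moduli space over $S^4$ is connected. We may keep the radial gauge fixed on $|\xi|\ge1$ along this path. Its velocity is then $O(|\xi|^{-3})$, hence square integrable on $\R^4$. After shrinking by a small factor $s$, the whole path is concentrated, and its grafts form a path of length $O(s)$. To join two grafts, we shrink the first, follow this path, and expand to the second.
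\end{proof}

\begin{lem}\label{near}
Suppose that $[A_i]\in M$ converges to $z$, and that $R_i\to0$ slowly enough. Then there are $\eta_i\to0$ and $(R_i,\eta_i)$-grafts $G_i=A_i+c_i$ such that $\|c_i\|_2$, $\|\,|c_i|^2\|_\sharp$ and $\|F_{G_i}-F_{A_i}\|_2$ tend to $0$.
\end{lem}

\begin{proof}
If $R_i\to0$ slowly, then $A_i-A\to0$ in $C^1$ outside the balls of radius $R_i$. Moreover, after rescaling by $R_i^{-1}$, the connection form of $A_i$ in the radial gauge of $A$ tends to $0$ smoothly on compact subsets of $\R^4-\{0\}$. Cut this form off between radii $3$ and $4$. For large $i$ the result is a connection $J_i'$ of charge $m$ on $S^4$. The rescaled metrics are Euclidean up to $O(R_i^2)$, so $\|F^+_{J_i'}\|_\sharp\to0$ by Lemma~\ref{sharp}.

Let $J_i=P(J_i')=J_i'+b_i$, so that $\|b_i\|_{1,2}\to0$. On compact subsets of $S^4-\{0\}$, the elliptic equation that defines $P(J_i')$ has smoothly converging coefficients, and $b_i\to0$ in $L^4$. Bootstrapping shows that $b_i\to0$ smoothly there. Consequently $|F_{J_i}|\le\eta_i|\xi|^{-4}$ for $|\xi|\ge1$, with $\eta_i\to0$. Also, on $|\xi|\ge1/2$ the radial gauge for $J_i$ differs from the given gauge by transformations that tend smoothly to the identity. We cut these off inside the unit ball and absorb them into $b_i$.

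Now scale back, and let $G_i$ be the graft of $J_i$. Then $c_i=b_i$ for $|\xi|\le R_i$. For $R_i\le|\xi|\le2R_i$ we have $R_i|c_i|+R_i^2|\nabla c_i|\to0$, and elsewhere $c_i\to0$ in $C^1$. The lemma follows from \eqref{hardy} and scale invariance.
\end{proof}

\subsection{Cauchy sequences.} We can now compare the two notions of convergence.

\begin{proof}[Proof of Theorem~\ref{completion}]
As $R,\eta\to0$, the instantons $P(G)$ converge to $z$, because convergence can be tested in $L^2$. They are eventually irreducible, since there are only finitely many reducibles. This proves the first statement. If $d\ge0$, the slices at the reducibles then show that $M$ is dense in $\Mb$.

Suppose that $[A_i]$ and $[A_i']$ both converge to $z$. We claim that the distance between them tends to $0$. If $z$ has no bubbles, this is clear in a slice. Otherwise, apply Lemma~\ref{near} to both sequences, with the same $R_i$ and $\eta_i$. Along the segment from $A_i$ to $G_i$ we have
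\[ F^+_{A_i+tc_i}=tF^+_{G_i}-t(1-t)(c_i\wedge c_i)^+. \]
Together with Lemma~\ref{graft}, this gives paths from $A_i$ to $A_i'$ whose $L^2$ lengths tend to $0$, and along which $\|F^+\|_\sharp\to0$ uniformly. Apply $P$. By \eqref{dP}, the lengths still tend to $0$. Every instanton on the resulting paths has a definite amount of energy in a ball of radius $R_i$, so it is irreducible for large $i$. This proves the claim.

Conversely, suppose that $[A_i]\to z$ and $\dist([A_i],[A_i'])\to0$. Lifting short paths with $\dot A\in H_A$, we may assume $\|A_i-A_i'\|_2\to0$. For $\phi\in C^\infty(X)$, the function $\int\phi|F_A|^2=-\int\phi\langle F_A\wedge F_A\rangle$ has derivative $\pm2\int d\phi\wedge\langle F_A\wedge h\rangle$ in the direction $h$, so it is Lipschitz on $M$. Thus the two sequences of energy measures have the same limit, and $[A_i']\to z$.

Since $\Mb$ is compact, a sequence in $M$ is therefore Cauchy exactly when it converges in $\Mb$, and two Cauchy sequences are equivalent exactly when their limits agree. A diagonal argument shows that the resulting bijection is a homeomorphism.
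\end{proof}

\section{Bubble strata}\label{bubble}

Here we study the metric near the irreducible instantons with one bubble or with two distinct bubbles. The first of these strata will produce the map $f$ in Lemma~\ref{product}, and the second will be used in Lemma~\ref{fix}. Let
\[ B_1=M(V_1)\times X,\qquad B_2=M(V_2)\times\{(x_1,x_2):x_1\ne x_2\}, \]
with the product metrics in which the metric of each copy of $X$ is multiplied by $4\pi^2$. We regard points of $B_\ell$ as points of $\Mb$.

\subsection{The model metric.} Identify $\R^4$ with the quaternions $\HH$, oriented so that $d\xi\wedge d\bar\xi$ is anti-self-dual. A change of frame for $T_xX$ has the form $\xi\mapsto g_-\xi g_+^{-1}$, where $g_\pm$ are unit quaternions, and it acts on $\Lambda^+$ through $g_+$. A change of frame for $\VV$ is conjugation by a unit quaternion $g$. Let $\nu$ be the bundle over $M(V_\ell)\times X$ with fiber $\HH$ and transformation rule
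\[ y\mapsto g\,y\,g_+^{-1}. \]
It exists locally and is determined up to sign, and it inherits a connection $D$ from $\VV$ and $\Lambda^+$. The bundles $\nu/\pm1$ and
\begin{equation}\label{ideals}
\mathfrak{so}(\nu)=\VV\oplus\Lambda^+
\end{equation}
are globally defined.

Let $E_\ell\to B_\ell$ be the bundle whose fiber is the product of the fibers of $\nu/\pm1$ at the points $([A],x_j)$, with the metric
\[ g_0=g_{B_\ell}+8\pi^2\sum_j|Dy_j|^2. \]
A point of $E_\ell$ is \emph{regular} if no $y_j$ vanishes.

\begin{thm}\label{collar}
Let $p\in B_\ell$, where $\ell\in\{1,2\}$. There is a homeomorphism $\Gamma$ from a neighborhood of $(p,0)$ in $E_\ell$ onto a neighborhood of $p$ in $\Mb$ which is the identity on the zero section. The number of bubbles of an image point is the number of vanishing $y_j$. On the regular points $\Gamma$ is a diffeomorphism into $M$, and
\[ \Gamma^*g_M=g_0+O(|y|^{3/2}). \]
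For $\ell=1$, the maps $\Gamma$ for different $p$ agree near the zero section.
\end{thm}

To construct $\Gamma$, we alter $A$ in disjoint balls of a fixed radius $r_0$ about the $x_j$. For $\ell=1$, the radius depends only on $X$. All pointwise estimates are made one ball at a time, so we again drop the index. Use normal coordinates $\xi$ and the radial gauge for $A$, and put
\[ r=|\xi|,\qquad\lambda=|y|,\qquad\rho=(r^2+\lambda^2)^{1/2},\qquad\zeta=y\xi^{-1}. \]
The form $Q(y)=\operatorname{Im}(\zeta\,d\bar\zeta)$ is quadratic in $y$ and is $O(\lambda^2r^{-3})$. The standard instanton of scale $\lambda$, in a gauge that is singular at the origin, is
\[ a=\frac{Q(y)}{1+|\zeta|^2},\qquad\text{with}\qquad|a|\le\frac{C\lambda^2}{r\rho^2},\qquad|F_a|^2=\frac{48\lambda^4}{\rho^8}. \]
Let $\beta=\beta(r/\lambda)$ be a cutoff equal to $0$ for $r\le\lambda$ and to $1$ for $r\ge2\lambda$. Let $\chi=\chi(r)$ equal $1$ for $r\le r_0/2$ and $0$ for $r\ge r_0$. Then
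\[ A'=\beta A+\chi a \]
defines a smooth connection on a bundle isomorphic to $V$. A change of frames replaces $\zeta$ by $g\zeta g_-^{-1}$ and conjugates $A'$ by $g$, so $[A']$ depends only on the regular point of $E_\ell$. Its curvature is
\begin{equation}\label{curv}
\begin{gathered}
F_{A'}=\beta F_A+\chi F_a+e,\\
e=d\beta\wedge A+(\beta^2-\beta)A\wedge A+d\chi\wedge a+(\chi^2-\chi)a\wedge a+\beta\chi[A\wedge a].
\end{gathered}
\end{equation}
Since $|A|\le Cr$ and the metric is Euclidean up to $O(r^2)$, we have $|F^+_{A'}|\le C\lambda^2/\rho^2$. Therefore
\[ \|F^+_{A'}\|_\sharp\le C\ep,\qquad\text{where }\ep=\sum_j\lambda_j^2|\log\lambda_j|, \]
and we may define $\Gamma_0(p,y)=[P(A')]$. This point tends to $p$ as $y\to0$, locally uniformly in $p$, and so it lies in $M$ for small $y$.

The forms $\chi Q(y_j)$ are integrable. Pairing them with $H_A$ defines a quadratic map $q(y)=\sum_j\Pi_A(\chi Q(y_j))\in H_A$, which depends smoothly on $p$.

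\begin{lem}\label{speed}
Consider a tangent vector at a regular point of $E_\ell$, with components $h\in H_A$, $w_j\in T_{x_j}X$ and $\dot y_j=Dy_j$, all of norm at most $1$. Locally uniformly in $p$, its image under $\Gamma_0$ has squared length
\[ \|h+dq(\dot y)\|_2^2+\sum_j\bigl(4\pi^2|w_j|^2+8\pi^2|\dot y_j|^2\bigr)+O(\ep). \]
\end{lem}

\begin{proof}
\emph{Step 1: the velocity of $A'$.} Represent the vector by a path $(A_t,x_t,y_t)$ with $\dot A_t\in H_{A_t}$, and use parallel frames for $TX$ and $\VV$ along it. We obtain coordinates $(t,\xi)$ on a tube in $\R\times X$. Differentiation in $t$ at a fixed point of $X$ is given by a vector field $T=\partial_t-W$. Here $W=w+O(r^2)$, because along each radial geodesic $W$ is a Jacobi field with initial value $w$ and initial derivative $0$.

Regard $A_t$ as a connection over $\R\times X$. In the radial gauge, all of its components, including that of $dt$, are smooth and $O(r)$. Regard $a$ as a connection over the tube by including the $dt$ component of $d\bar\zeta$ in its definition. The $dt$ component of $a$ is $O(\lambda/\rho^2)$. Then $\beta A+\chi a$ is a connection over $\R\times X$, with curvature given by \eqref{curv}. The contraction $\alpha$ of this curvature with $T$ is the velocity of $A'_t$ in a suitable gauge. Thus
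\begin{equation}\label{alpha}
\alpha=\beta h+\chi\sigma+\theta,\qquad\sigma=\iota_{\partial_t-w}F_a,\qquad\theta=\iota_Te-\chi\,\iota_{W-w}F_a,
\end{equation}
where all forms are restricted to a slice $t=\mathrm{const}$. Outside the balls, $\alpha=h$. The term $e$ vanishes for $r\le\lambda$. For $r\ge\lambda$, every component of $a$ is $O(\lambda/r^2)$, with spatial derivatives $O(\lambda/r^3)$. Inspection of \eqref{curv} gives
\begin{equation}\label{theta}
|\theta|+\rho|\nabla_{A'}\theta|\le C\lambda/\rho .
\end{equation}

The connection $a$ is pulled back by the map $\zeta=y\xi^{-1}$, under which $\partial_t$ and $-\xi y^{-1}\dot y$ have the same image. Hence
\[ \sigma=\iota_KF_a,\qquad K=-w-\xi y^{-1}\dot y, \]
and $|\sigma|+\rho|\nabla_a\sigma|\le C\lambda/\rho^3$. In the Euclidean metric $K$ is a conformal vector field, so $d_a^+\sigma=0$. The two-form $dK^\flat$ is self-dual, hence orthogonal to $F_a$, so $d_a^*\sigma=0$ as well. Since $F_a$ is anti-self-dual, we also have
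\begin{equation}\label{flat}
\int_{\R^4}|\sigma|^2=\frac12\int_{\R^4}|K|^2|F_a|^2=4\pi^2|w|^2+8\pi^2|\dot y|^2 .
\end{equation}

\emph{Step 2: $\alpha$ is almost harmonic.} Put $\gamma=A'-A=(\beta-1)A+\chi a$, so that $|\gamma|\le C\lambda^2/(r\rho^2)$. Since $D_Ah=0$, we have $|D_{A'}(\beta h)|\le C(|d\beta|+\beta|\gamma|)$. Since $\sigma$ is harmonic for $a$ and the Euclidean metric, we have $|D_{A'}(\chi\sigma)|\le C(r|\sigma|+r^2|\nabla_a\sigma|)$. With \eqref{theta}, these give $|D_{A'}\alpha|\le C\lambda/\rho^2$ in each ball. The function $r^{-2}$ lies in $L^{4/3}$, the norm $\|\alpha\|_2$ is bounded, and $\|P(A')-A'\|_4\le C\ep$. It follows that
\[ \|D_{P(A')}\alpha\|_{4/3}\le C\sum\lambda_j . \]

For instantons $A''$ near $p$, sections $\phi$ of $V$ satisfy $\|\phi\|_4\le C\|d_{A''}\phi\|_2$. Otherwise we would find a sequence of instantons converging to $p$, and sections with $\|\phi\|_2=1$ and $\|d_{A''}\phi\|_2\to0$. These sections are bounded in $L^4$, so a subsequence converges to a nonzero parallel section for the irreducible connection $A$, which is impossible.

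This inequality and \eqref{coercive} bound the two non-harmonic terms in the Hodge decomposition of $\alpha$:
\[ \|\alpha-\Pi_{P(A')}\alpha\|_2\le C\|D_{P(A')}\alpha\|_{4/3}\le C\sum\lambda_j . \]
By orthogonality and \eqref{dP}, the squared length that we want is $\|\alpha\|_2^2+O(\ep)$.

\emph{Step 3: the norm of $\alpha$.} Away from the centers of the balls we may compare $\alpha$ with $h$. By \eqref{alpha} and \eqref{theta}, we have $\alpha-h=\chi\sigma+O(\lambda/\rho)$ in each ball. The integral of $\lambda^2/\rho^4$ over the ball is $O(\ep)$. This controls the cross term and the error from the metric, and so \eqref{flat} gives
\begin{equation}\label{diag}
\|\alpha-h\|_2^2=\sum_j\bigl(4\pi^2|w_j|^2+8\pi^2|\dot y_j|^2\bigr)+O(\ep).
\end{equation}

It remains to find $\langle h,\alpha-h\rangle$. Let $\phi$ be the value on $T$ of the form $(\beta-1)A+\chi a$, so that $|\phi|\le C\lambda/(r\rho)$. Then
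\[ \alpha-h=\dot\gamma-d_A\phi-[\gamma,\phi], \]
where $\dot\gamma$ is computed at a fixed point of $X$ in the original gauge of $A_t$. The second term is orthogonal to $h$, because $d_A^*h=0$ and $\phi=O(1/r)$ produces no boundary term. The third term has $L^1$ norm $O(\lambda^2)$.

There are three contributions to $\dot\gamma$. The term $(\beta-1)A$ contributes a bounded form supported in $r\le2\lambda$. The motion of the coordinates and the gauge contributes $O(|a|+|\partial_\xi a|)=O(\lambda^2/(r^2\rho^2))$. Since $a=Q-Q\lambda^2/\rho^2$, the variation of $y$ contributes $\chi\,dQ(\dot y)+O(\lambda^3/(r^3\rho^2))$. Each of these errors has $L^1$ norm $O(\ep)$. As $h$ is bounded,
\[ \langle h,\alpha-h\rangle=\langle h,dq(\dot y)\rangle+O(\ep). \]
The lemma follows from this, \eqref{diag}, and the bound $\|dq(\dot y)\|_2^2\le C\ep$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{collar}]
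Let $\Theta(p,y)$ be obtained by parallel transport of $y$, for unit time, along the geodesic in $B_\ell$ with initial velocity $q(y)$. Near the zero section $\Theta$ is a diffeomorphism, and $\Theta^*g_0$ is the quadratic form of Lemma~\ref{speed}, up to $O(|y|^2)$. Thus $\Gamma=\Gamma_0\circ\Theta^{-1}$ satisfies the required estimate. Since $\dim E_\ell=d$, it is a local diffeomorphism on the regular points near $(p,0)$.

Let $U$ be a small closed ball about $(p,0)$. The map $\Gamma$ is Lipschitz on the regular part of $U$, so by Theorem~\ref{completion} it extends continuously to $U$. It is the identity on the zero section. The curvatures of $A'$ and $P(A')$ differ by $O(\ep)$ in $L^2$, and the atoms of an energy measure are multiples of $8\pi^2$, so the number of bubbles is as stated. In particular, $(p,0)$ is the only preimage of $p$.

It remains to show that $\Gamma$ is a local homeomorphism. Choose an open set $\Omega\subset M$ as in Theorem~\ref{gluing}, disjoint from $\Gamma(\partial U)$. Then $\Gamma^{-1}(\Omega)\to\Omega$ is a proper local diffeomorphism, hence a covering. One component $Y$ of $\Gamma^{-1}(\Omega)$ contains all regular points near $(p,0)$. Therefore $\pi_1(Y)$ surjects onto the fundamental group $\mathbb{Z}_2^\ell$ of the regular part of $U$. It also injects into $\pi_1(\Omega)=\mathbb{Z}_2^\ell$. So $Y\to\Omega$ has degree one, and is an isometry for the metric $\Gamma^*g_M$. Passing to completions, we see that $\Gamma$ identifies a neighborhood of $(p,0)$ with a neighborhood of $p$.
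\end{proof}

\subsection{Isometries and normal connections.} We next show that an estimate as precise as that of Theorem~\ref{collar} makes the connection $D$ visible to isometries. The proof approximates a map of small distortion by a rigid motion at every scale, an idea of John \cite{jo}.

Let $\nu\to Y$ and $\nu'\to Y'$ be any Euclidean bundles of rank four, with metric connections, over Riemannian manifolds. Define $g_0$ and $g_0'$ on their total spaces as above.

\begin{lem}\label{normal}
Let $\Psi$ be a homeomorphism between open subsets of $\nu/\pm1$ and $\nu'/\pm1$ that matches the zero sections. Suppose that, off the zero sections, $\Psi$ is an isometry for Riemannian metrics of the form $g_0+O(|y|^{3/2})$ and $g_0'+O(|y'|^{3/2})$. Then near each point of $Y$ in its domain, $\Psi$ lifts to a map from $\nu$ to $\nu'$, uniquely up to sign. The lift is differentiable at the points of $Y$, with derivative $d\psi\oplus L$, where $\psi=\Psi|_Y$ is a local isometry and $L\colon\nu\to\psi^*\nu'$ is orthogonal and parallel.
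\end{lem}

\begin{proof}
Locally, $\nu-Y$ is the universal cover of its quotient by $\pm1$. Hence $\Psi$ lifts to a homeomorphism, which we again call $\Psi$. It is bi-Lipschitz for $g_0$ and $g_0'$, so $|y'|$ is comparable to $|y|$. For $p\in Y$, it follows that $\Psi$ distorts distances in the ball of radius $s$ about $p$ by a factor $1+O(s^{3/2})$. The same holds for Euclidean distances in normal coordinates at $p$ and $\Psi(p)$. By polarization,
\[ \langle\Psi(v),\Psi(v')\rangle=\langle v,v'\rangle+O(s^{7/2})\qquad\text{for }|v|,|v'|\le s. \]
Letting $v'$ run through an orthogonal basis of vectors of length $s$, we find an orthogonal map $T_{p,s}$ with $\Psi(v)=T_{p,s}v+O(s^{5/2})$ for $|v|\le s$. Then $T_{p,s}-T_{p,s/2}=O(s^{3/2})$. Summing over dyadic scales gives an orthogonal map $T_p$ with
\begin{equation}\label{taylor}
\Psi(v)=T_pv+O(|v|^{5/2}),
\end{equation}
locally uniformly in $p$.

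Let $p_1=\exp_p(w)\in Y$ with $|w|=s$. Let $S$ and $S'$ be the parallel transports from $p$ to $p_1$ and from $\Psi(p)$ to $\Psi(p_1)$. For $|v|\le s$, the points $\exp_{p_1}(Sv)$ and $\exp_p(w+v)$ are at distance $O(s^3)$, and the same is true in the target. Applying \eqref{taylor} at both $p$ and $p_1$, we get
\[ T_{p_1}S-S'T_p=O(s^{3/2}). \]
So $T$ is continuous along $Y$, and $\psi$ is a $C^1$ local isometry, hence smooth. Since $3/2>1$, the covariant derivative of $T$ along $Y$ vanishes. Finally, $T$ carries $TY$ to $TY'$ and therefore $\nu$ to $\nu'$, and along $Y$ the Levi-Civita connection of $g_0$ is the sum of that of $Y$ and $D$.
\end{proof}

\p{Remark.} Changing $D$ changes $g_0$ by $O(|y|)$. Thus the leading term of the metric does not see the normal connection, whereas any exponent greater than $1$ would serve in place of $3/2$.

\section{Proof of Main Theorem}

Let $\cM$ be a deep component of $M(V)$, and let $\Phi\colon\cM\to\cM'$ be an isometry onto a component of $M(V')$. Since $M(V_2)$ is nonempty, the common dimension $d$ is at least $16$. By Theorem~\ref{completion}, $\Phi$ extends to a homeomorphism between the closures of $\cM$ and $\cM'$.

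The closure of $\cM$ is open in $\Mb$, so it contains a point $z=([A_2],x_1,x_2)$ of $B_2$. Let $\cN_2$ be the component of $M(V_2)$ containing $[A_2]$, and let $\cN$ be the component of $M(V_1)$ whose closure contains the connected set $\cN_2\times X$. Then $\cN\times X$ is a component of $B_1$. It lies in the closure of $\cM$, since it accumulates at $z$.

\begin{lem}\label{strata}
Consider any good pair $(X,V)$ such that $d\ge16$, or such that no $V_\ell$ carries a reducible instanton. Let $Y$ be a manifold, possibly a point. Then $B_1\times Y$ is the set of points near which $\partial M\times Y$ is a manifold of dimension $d-4+\dim Y$.
\end{lem}

\begin{proof}
The set $B_1$ is open in $\partial M$ and has dimension $d-4$. We show that every other point of $\partial M$ is a limit of points at which $\partial M$ has the wrong local homology. This property persists after multiplying by $Y$.

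Near a point of $B_2$, Theorem~\ref{collar} identifies $\partial M$ with the product of $\R^{d-8}$ and the cone on two copies of $\R P^3$, so the local homology is wrong. Any point with at least two bubbles is a limit of points of $B_2$, because under either hypothesis $M(V_2)$ is dense in $\Mb(V_2)$ by Theorem~\ref{completion}.

The remaining points are reducible, so we may assume $d\ge16$. A reducible with no bubble is isolated in $\partial M$. Near a reducible with one bubble, $\partial M$ is the product of $\R^4$ and the cone on $\C P^{n-1}$, where $2n-1=d-8$. Since $n>2$, this link is not a homology sphere.
\end{proof}

Thus $\Phi$ restricts to a homeomorphism
\[ \psi\colon\cN\times X\to\cN'\times X', \]
where $\cN'$ is a component of $M(V_1')$. By Theorem~\ref{collar} and Lemma~\ref{normal}, $\psi$ is a Riemannian isometry. We need a way to single out the factor $X$.

Given a connection with curvature $F$ over a connected Riemannian manifold, define its \emph{parallel kernel} to be the largest parallel subbundle of the tangent bundle whose vectors all satisfy $\iota_vF=0$. The holonomy group of $X$ fixes no nonzero vector, since $b_1(X)=0$. Averaging over this group shows that any parallel subbundle $E$ of the tangent bundle of a Riemannian product $Y\times X$ splits as
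\begin{equation}\label{split}
E=(E\cap TY)\oplus(E\cap TX).
\end{equation}

\begin{lem}\label{kernel}
Let $Y$ be a component of some $M(V_\ell)$. Over $Y\times X$, the parallel kernel of $\VV$ is zero. If $\Lambda^+$ is not flat, then its parallel kernel is $TY$.
\end{lem}

\begin{proof}
Let $E$ be the parallel kernel of $\VV$. For $v\in TX$ we have $|\iota_vF_A|^2=\frac12|v|^2|F_A|^2$, and an irreducible $A$ is not flat. So $E\cap TX=0$ by \eqref{univ}. If $h\in H_A$ lies in $E$ at one point of $\{[A]\}\times X$, then it does so at every point, and $h=0$ by \eqref{univ}. Now apply \eqref{split}.

The parallel kernel of $\Lambda^+$ contains $TY$. If it is larger, but is not everything, then $X$ is a Riemannian product by de Rham's theorem, and one of its factors is tangent to the kernel. Both factors are closed and simply connected, so they are two-spheres. The curvature of $\Lambda^+$ is then the sum of their Gauss curvature forms. By the Gauss--Bonnet theorem neither form vanishes identically, a contradiction.
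\end{proof}

\begin{lem}\label{product}
There is an orientation-preserving isometry $f\colon X\to X'$ with $f^*V'\cong V$ such that $\psi([A],x)=(f_*[A],f(x))$.
\end{lem}

\begin{proof}
The maps $L$ given by Lemma~\ref{normal} agree on overlaps up to sign. They therefore define a global parallel isomorphism of Lie algebra bundles $\mathfrak{so}(\nu)\cong\psi^*\mathfrak{so}(\nu')$, which preserves or exchanges the two ideals in \eqref{ideals}. The curvature of $\VV$ is unbounded on $\cN\times X$, because bubbles form in $\cN$. The curvature of $\Lambda^+_{X'}$ is bounded. So there is no exchange, and as bundles with connection,
\begin{equation}\label{iso}
\VV\cong\psi^*\VV',\qquad\Lambda^+_X\cong\psi^*\Lambda^+_{X'}.
\end{equation}

We claim that $d\psi(TX)=TX'$. If $\Lambda^+_X$ is not flat, this follows from \eqref{iso} and Lemma~\ref{kernel} by taking orthogonal complements.

Suppose that $\Lambda^+_X$, and hence $\Lambda^+_{X'}$, is flat. Then $X$ and $X'$ carry nonzero parallel self-dual forms. The product of such a form with a parallel section would lie in the cokernel of $d_A^+$, so goodness implies that there are no reducibles. Extend $\psi$ to the completions $\overline{\cN}\times X$ and $\overline{\cN'}\times X'$. By Lemma~\ref{strata}, applied to $V_1$ and $V_1'$, the extension takes $(\cN_2\times X)\times X$ onto some $(\cN_2'\times X')\times X'$. Multiply the charts of Theorem~\ref{collar} by the last factors and apply Lemma~\ref{normal}. We find that this restriction is an isometry which locally preserves the normal connections. By \eqref{ideals} and Lemma~\ref{kernel}, their parallel kernels are the tangent bundles of the last factors. So for $p\in\cN_2\times X$, the slice $\{p\}\times X$ is mapped isometrically onto a slice $\{p'\}\times X'$.

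For $[A]\in\cN$ close to $p$, the projection of $\psi(\{[A]\}\times X)$ to $X'$ therefore has nonzero degree, and so has rank four somewhere. By \eqref{split}, the parallel subbundle $d\psi(TX)$ contains $TX'$. This proves the claim.

Hence $\psi=\psi_1\times f$, where $f\colon X\to X'$ is an isometry. Restricting \eqref{iso} to $\{[A]\}\times X$ gives $f^*\psi_1([A])=[A]$. Both connections are anti-self-dual and not flat, so $f$ preserves orientation. We also get $f^*V_1'\cong V_1$, and hence $f^*V'\cong V$.
\end{proof}

To pass from the boundary to the interior, we use a form of Newman's theorem on periodic maps \cite{ne}, with its standard proof by degree.

\begin{lem}\label{newman}
Let $\cM_0$ be any component of $M(V)$, and let $G$ be the group of its isometries that fix pointwise a given subset of its closure. Suppose that for each $\tau\in G$ there is a sequence of smooth charts of $\cM_0$, defined on the unit ball of $\R^d$, in which $\tau$ converges to the identity uniformly on compact sets. Then $G$ is trivial.
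\end{lem}

\begin{proof}
The completion of $\cM_0$ is compact, so $G$ is a compact Lie group by the theorems of Arzel\`a--Ascoli and Myers--Steenrod. If it is nontrivial, it has an element $\tau$ of prime order $n$. Choose a chart in which every power of $\tau$ moves the points of the ball of radius $1/2$ by less than $1/10$. Then $\tau$ preserves orientation there. On this ball, the map $\mu(v)=\frac1n\sum_j\tau^j(v)$ has degree one over all points within $1/10$ of the origin, and the fibers over these points are invariant under $\tau$. The fixed set of $\tau$ has measure zero, so a generic such fiber is a union of free orbits of regular points. Thus $n$ divides the degree, a contradiction.
\end{proof}

\begin{lem}\label{fix}
An isometry $\tau$ of $\cM$ that fixes $\cN\times X$ pointwise is the identity.
\end{lem}

\begin{proof}
Use the chart of Theorem~\ref{collar} at $z$. A point near $z$ with exactly one bubble has its connection near $([A_2],x_1)$ or $([A_2],x_2)$ in $\Mb(V_1)$, so it lies in $\cN\times X$. By continuity, $\tau$ fixes both sheets $\{y_1=0\}$ and $\{y_2=0\}$ pointwise.

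Dilate the chart about $z$ by factors tending to infinity. The rescaled metrics converge to the flat metric on
\[ \R^{d-8}\times(\R^4/\pm1)\times(\R^4/\pm1). \]
The rescalings of $\tau$ subconverge to distance-preserving maps of this cone that fix both sheets. A point $(v,y_1,y_2)$ is determined by its nearest points $(v,0,y_2)$ and $(v,y_1,0)$ on the two sheets, so every such limit is the identity. Restrict to a Euclidean ball disjoint from the sheets, and apply Lemma~\ref{newman}.
\end{proof}

These lemmas combine to give the Main Theorem and its corollaries.

\begin{proof}[Proof of the Main Theorem]
Let $f$ be given by Lemma~\ref{product}. The isometry $f_*^{-1}\Phi$ fixes $\cN\times X$ pointwise. Since the closures of distinct components are disjoint, it takes $\cM$ to itself. By Lemma~\ref{fix}, it is the identity. The map $f$ is unique because it can be read off from the action of $f_*$ on bubbles.
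\end{proof}

\begin{proof}[Proof of Corollary~\ref{torelli}]
It suffices to know that $M(V_2)$ is nonempty, for then Theorem~\ref{completion} provides a deep component. Taubes proved that, for fixed $X$ and $w_2$, irreducible instantons exist in every sufficiently large charge \cite{ta2} \cite{ta3}. If $w_2(V)=0$ and $k\ge3$, apply Theorem~\ref{completion} to the trivial connection with $k-2$ bubbles.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sphere}]
The moduli space is connected, so for $k\ge3$ the Main Theorem applies. Let $k=2$, and let $\Phi$ be an isometry. Now $\partial M$ is the union of the open $9$-manifold $B_1$ and the $8$-dimensional set $\Sym^2S^4$. Hence $\Phi$ takes some nonempty open set $U\subset B_1$ into $B_1$, and we may take $U$ to be a product of small balls. We apply Lemma~\ref{normal} there, and write $\psi=\Phi|_U$.

The instantons of charge one are the conformal images of the standard one \cite{ahs}. Consequently, the curvature of each spans $\mathfrak{so}(3)$ at every point, each is determined by its energy density on any open set, and only the standard one has constant density on an open set. So the curvature of $\VV$ is not parallel on $U$, while that of $\Lambda^+$ is. The two ideals are therefore not exchanged, and \eqref{iso} holds over $U$.

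At every point, the kernel of the curvature of $\Lambda^+$ is $TM(V_1)$. Thus $\psi=\psi_1\times f$, where $f$ is a local isometry of $S^4$ and so extends to a global one. By \eqref{iso}, $f$ preserves orientation, and $\psi_1([A])$ and $f_*[A]$ have the same energy density on an open set. It follows that $f_*^{-1}\Phi$ fixes $U$ pointwise.

For any isometry that fixes $U$ pointwise, the map $L$ induces parallel automorphisms of $\VV$ and $\Lambda^+$. These commute with the curvatures, so they are trivial and $L=\pm1$. By Lemma~\ref{normal}, the rescalings of the isometry about a point of $U$ converge to the identity. Lemma~\ref{newman} now gives $\Phi=f_*$.
\end{proof}

\end{document}
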